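\documentclass{amsart}
\usepackage{amssymb,latexsym}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bdd}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\keywords{Heegaard splitting, Heegaard genus, double cover}

\title{Heegaard genus can drop arbitrarily in a double cover}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} Counterexamples to a conjecture of Shalen: Passing to a double cover can lower the Heegaard genus of a closed hyperbolic $3$-manifold by an arbitrarily large amount, and even by a fixed proportion.
\end{abstract}

\maketitle

\section{Introduction and basic background}

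Heegaard splittings behave well under connected sum. Genus is additive, by Haken's lemma, and a sum of unstabilized splittings is unstabilized, by the solutions of the Gordon Conjecture due to Bachman \cite{Ba} and to Qiu and Scharlemann \cite{QS}. They behave less well when manifolds are glued along tori or annuli, since the handles on one side can then do some of the work of the other \cite{Ko, SS, SW, LQ}.

Much less is known about finite covers. A splitting lifts to a splitting, so the genus $g(\tilde N)$ of a cover is bounded above in terms of $g(N)$ and the degree. The difficulty is to bound it below. Reid \cite{Re} discovered that a cover of a hyperbolic manifold can be simpler than the manifold itself, and one-sided Heegaard splittings \cite{Ru} give double covers in which the genus drops by one; see \cite{Sh}. Shalen \cite{Sh} conjectured that nothing worse can happen:

\begin{conj} \label{conj} If $\tilde N$ is a finite cover of a compact orientable hyperbolic $3$-manifold $N$, then $g(\tilde N) \geq g(N) - 1$.
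\end{conj}

In its favor, Rieck and Rubinstein \cite{RR} showed that $g(N) \leq 4h - 3$ if a double cover of $N$ has a strongly irreducible splitting of genus $h$. We know of no earlier example, hyperbolic or not, in which the genus drops by two. We will prove:

\begin{thm} \label{thm:main} For every $\epsilon > 0$ there are closed orientable hyperbolic $3$-manifolds $N$ of arbitrarily large Heegaard genus with connected double covers $\tilde N$ such that
$$g(\tilde N) \leq \left(\tfrac{12}{13} + \epsilon\right) g(N).$$
\end{thm}

So Conjecture \ref{conj} is false, and stays false if $1$ is replaced by any constant. No bound on the rank of $\pi_1(N)$ can prove this, since $\rank \pi_1(N) \leq g(\tilde N) + 1$. (In particular, these are new examples of hyperbolic manifolds whose rank is less than their genus. The first are due to Li \cite{Li}.) We do not claim that $12/13$ is optimal, and we leave open whether $g(\tilde N)/g(N)$ is bounded away from zero.

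The strategy is to combine the two phenomena mentioned above. We first build a toroidal manifold $M$ from three kinds of pieces. The {\em donors} come from one-sided splittings, and need no more handles in the double cover than in $M$. The {\em tower} needs many handles on its own, but the handles of the donors can stand in for them. This is the mechanism of \cite{Ko, SW, LQ}. The {\em junctions} are products $(\text{planar surface}) \times S^1$, and a donor can help the tower only along disjoint arcs in these planar surfaces. In the cover there is room for all the arcs. In $M$ about a quarter of them are blocked. Dehn surgery on a link that avoids the arcs then makes the example hyperbolic.

\bigskip

All $3$-manifolds are compact and orientable, and surfaces are orientable unless we say otherwise. A {\em Heegaard splitting} $X = V \cup_H W$ divides $X$ into two compression bodies, and $g(X)$ is the least genus of such an $H$. If $X$ is connected and has a handle structure with $c_i$ handles of index $i$, then $g(X) \leq 1 + c_1 - c_0$. A {\em meridian} of $V$ is an essential curve in $H$ that bounds a disk in $V$. The splitting is {\em strongly irreducible} if both sides have meridians and each meridian of $V$ meets each meridian of $W$. We will use the following known results.

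\medskip

{\bf Thin position} \cite{CG, ST}. A closed irreducible $3$-manifold of genus $g \geq 2$ can be cut along disjoint closed incompressible surfaces, the {\em thin levels}, into {\em blocks} with strongly irreducible splittings, whose surfaces are the {\em thick levels}. Building the blocks in a suitable order, each $V$ before its $W$, gives a handle structure with $c_1 - c_0 = g - 1$. There are at most $g$ blocks, and every level has genus at most $g$.

\medskip

{\bf No nesting} \cite{Sc}. An essential curve on a strongly irreducible Heegaard surface that bounds an embedded disk in the manifold, transverse to the surface, is a meridian of one of the two sides.

\medskip

{\bf Excellent arcs} \cite{My}. A nonempty family of disjoint proper arcs in a solid torus is homotopic rel endpoints to a family whose exterior is irreducible, $\bdd$-irreducible, atoroidal and anannular.

\medskip

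{\bf Dehn filling} \cite{MR, FP}. Fill all cusps of a finite volume hyperbolic manifold $X$. If each filling slope, and each slope meeting it once, is sufficiently long, then the result is hyperbolic and has genus $g(X)$.

\section{A digression on surfaces and distance}

This section records a version of the argument of Hartshorn \cite{Ha} and Bachman--Schleimer \cite{BS}. Let $P$ be a compact connected surface with $\chi(P) \leq -2$, and let $\dist$ be distance in its graph of arcs and curves.

Suppose $P \times [0,1]$ lies in a $3$-manifold $X$, with $\bdd P \times [0,1] \subset \bdd X$, and write $P_t = P \times \{t\}$. Let $S \subset X$ be a properly embedded surface in general position with respect to these levels, meeting $\bdd P \times [0,1]$ in vertical arcs. A component of $S \cap P_t$ is {\em visible} if it is an essential arc or a non-peripheral essential circle in $P_t$. We say $S$ is {\em $L$-bounded} if $\chi(S) \geq -L$ and either $S$ is connected or all its components have negative Euler characteristic.

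\begin{lemma} \label{lemma:cross} For each $L$ there is a $K$ with this property. Suppose $S$ is $L$-bounded, and $\cD_0, \cD_1$ are sets of curves in $P$ with $\dist(\cD_0, \cD_1) > K$ such that
\begin{enumerate}
\item for $i = 0, 1$, $S \cap P_i$ is disjoint from some curve in $\cD_i$, and
\item if a component of $S \cap P_t$ is trivial in $S$, and is not a circle that is trivial in $P_t$, then some visible component of $S \cap P_t$ is within distance $1$ of $\cD_0 \cup \cD_1$.
\end{enumerate}
Then some regular level has no visible component.
\end{lemma}

\begin{proof} Suppose each regular level has a visible component $x_t$. The intersections on the two sides of a critical level can be made disjoint in $P$, so $x_t$ moves in steps of length at most $1$. By (1) it starts near $\cD_0$ and ends near $\cD_1$. So there are regular values $u < v$ with $\dist(x_u, x_v) \geq K - 8$ such that $x_t$ is at distance at least $3$ from $\cD_0 \cup \cD_1$ for all $t \in [u,v]$. By (2), on these levels a component that is trivial in $S$ is a circle that is trivial in $P$.

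At least $K - 12$ distinct vertices $x_t$, $u < t < v$, are at distance at least $2$ from both $x_u$ and $x_v$. They are disjoint and nontrivial in $S$. If $K$ is large then two of them, $x$ and $y$, cobound an annulus or rectangle in $S$. Going across it from $x$, let $z$ be the first component of $S \cap (P_u \cup P_v)$ parallel to $x$, or let $z = y$ if there is none. The part between $x$ and $z$ leaves $P \times [u,v]$ only in disks whose boundaries are trivial in $P$. So $x$ and $z$ are homotopic in $P$, contrary to the choice of $x$ and $y$.
\end{proof}

A {\em relative compression body} $C$ is obtained from $P \times I$ by attaching $2$-handles and $3$-handles on one side. Its {\em disk set} consists of the essential curves of $P$ that bound disks in $C$, and $\bdd_- C$ is the closure of $\bdd C - P$.

\begin{lemma} \label{lemma:small} Let $X = C_0 \cup_P C_1$ be a union of relative compression bodies whose disk sets are nonempty and more than $K$ apart. Then $X$ is irreducible, and each closed connected incompressible surface with $\chi \geq -L$ can be isotoped into a collar of $\bdd X$.

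If both $\bdd_- C_i$ consist of annuli, then also $\bdd X$ is incompressible, and each connected incompressible surface with essential boundary and $\chi \geq -L$ is $\bdd$-parallel.
\end{lemma}

\begin{proof} Let $S$ be an essential sphere or disk, or one of the incompressible surfaces in question, with $\bdd S$ meeting $\bdd P$ minimally. Let $P \times [0,1]$ be the complement of thin neighborhoods of spines of the $C_i$, and let $\cD_i$ be the disk sets. Then (1) holds.

For (2), take an innermost circle or outermost arc in $S$, ignoring circles that are trivial in $P$. A circle lies in a disk set. An arc joins the two boundary circles of an annulus of $\bdd_- C_i$, so it is visible, and it cuts off a disk in $C_i$ that crosses this annulus once. The frontier of a neighborhood of the disk and annulus is an essential disk that misses the arc.

So some level has no visible component. If it contains arcs, they are essential in $S$ by what was just said, so $S$ is $\bdd$-compressible and hence is a $\bdd$-parallel annulus. Otherwise remove the trivial circles, by surgery if $S$ is a sphere or disk and by isotopy if not. Now $S$ meets the level only near its boundary. It can likewise be made to miss complete systems of disks for $C_0$ and $C_1$, so it lies in a ball or in a collar of $\bdd X$. This rules out essential spheres and disks, and gives the other conclusions.
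\end{proof}

\section{The framework part 1: Donors}

Fix integers $b \geq 2$, $\ell \geq 1$ and $L$, and put $s = 2b\ell$. Let $C$ be the exterior of a trivial tangle of $s$ strands in a ball, and let $P \subset \bdd C$ be the $2s$-holed sphere. Let $J$ be the orientable $I$-bundle over the $s$-holed projective plane. Its $\bdd I$-bundle is also a $2s$-holed sphere. Gluing $C$ to $J$ gives the exterior $D$ of a link in $\RP^3$. Glue so that the link has $\ell$ components, each containing $2b$ strands.

Regard each torus of $\bdd D$ as $(\text{circle}) \times S^1$, with the fibers $\{\text{point}\} \times S^1$ encircling the link. The base circle has $2b$ {\em marked points}, one for each strand.

The double cover $\tilde D$ induced by $S^3 \to \RP^3$ is the exterior of a link in $s$-bridge position. It is trivial over $\bdd D$, since $2b$ is even. The lower half of $\tilde D$ is made from collars of $s$ annuli in $\bdd \tilde D$ by adding $s - 1$ one-handles, and the upper half is symmetric. This gives:

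\bigskip

{\bf Cover Property:} $\tilde D$ has a Morse function whose interior critical points are $s-1$ of index $1$ and $s-1$ of index $2$. On each boundary torus the function depends only on the base circle, where it oscillates between $-1/8$ and $1/8$ with its extrema at the marked points. It increases into $\tilde D$ at the minima and decreases into $\tilde D$ at the maxima.

\bigskip

On each boundary torus choose two adjacent marked points. Arrange the strands of the tangle in a row so that each chosen pair is adjacent. Let $\alpha_D \subset C$ consist of the $\ell$ standard tunnels joining these pairs. We may assume each lift of a tunnel contains a bounded number of critical points of the restricted Morse function, and none of the function itself.

\begin{prop} \label{prop:donor} The gluing can be chosen so that
\begin{enumerate}
\item $\rank \pi_1(D) \geq 2b\ell$;
\item $D$ is irreducible and $\bdd$-irreducible, and each connected incompressible surface in $D$ with empty or essential boundary and $\chi \geq -L$ is $\bdd$-parallel;
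\item no arc of $\alpha_D$ is homotopic into $\bdd D$, and the exterior of $\alpha_D$ in $D$ contains no incompressible torus.
\end{enumerate}
\end{prop}

We call such a $D$ a {\em donor}.

\begin{proof} Use coefficients $\Z_3$, twisted so that each fiber acts by $-1$. Such a system exists on $J$ because $s$ is even. The annuli in $\bdd D$ are acyclic. So, by duality, the images of $H^1(C)$ and $H^1(J)$ are Lagrangian in $H^1(P)$, which is the ordinary $\Z_3$-cohomology of the double cover of the sphere branched at $2s$ points. Pure braids act on the integral homology of that surface as the level $2$ congruence subgroup of the symplectic group \cite{AC}. This subgroup maps onto the symplectic group over $\Z_3$. So, after regluing by a pure braid, the two Lagrangians are equal.

Then $H^1(D) \to H^1(C) \cong \Z_3^{s-1}$ is onto. A group with $r$ generators has twisted $H^1$ of dimension at most $r-1$, which proves (1). It also follows that the two fibers joined by a tunnel can be sent to distinct reflections by a homomorphism from $\pi_1(D)$ to the affine group of $\Z_3$. So they do not commute, and the tunnel is not homotopic into $\bdd D$.

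All this survives regluing by elements of a finite index subgroup of the mapping class group of $P$. We use that freedom to make the distance large, as in \cite{He}. Let $\cD$ be the disk set of $C$, and choose a maximal system of disjoint, non-parallel disks. Any other disk has a wave in a pair of pants bounded by three of them. Consider the open set of laminations that cross every disk of the system and contain all three seams of each such pair of pants. By Klarreich's description \cite{Kl} of the boundary of the hyperbolic \cite{MM} curve graph, no ending lamination in this set is a limit of $\cD$.

Choose a pseudo-Anosov map $\theta$ with repelling lamination in this set, and with attracting lamination $\lambda$ not fixed by the involution $\iota$ of $P$ that comes from $J$. As $p \to \infty$, the sets $\theta^p \cD$ and $\iota \theta^p \cD$ converge uniformly to the distinct boundary points $\lambda$ and $\iota\lambda$. So the distance between them tends to infinity. They are the two disk sets of $\tilde D$ after regluing by $\theta^p$. Take $p$ large and sufficiently divisible. Lemma \ref{lemma:small}, with $2L$ in place of $L$, then applies to $\tilde D$. Incompressible surfaces lift to incompressible surfaces, and essential ones to essential ones, so (2) follows.

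Finally, removing the lifts of $\alpha_D$ from the two halves of $\tilde D$ leaves relative compression bodies with smaller, nonempty disk sets. By Lemma \ref{lemma:small} an incompressible torus in their union would lie in a collar of the boundary. That is impossible, since the boundary components have genus two.
\end{proof}

\section{The framework part 2: The tower}

From now on $n$ is a large integer, $k$ is a much larger one, and
$$q = n^2, \qquad m = nq, \qquad \gamma = n^2 k, \qquad b = k+3.$$
The symbol $O(1)$ denotes a quantity bounded in terms of $n$ alone. Fix $L$ large enough to bound the total of $-\chi$ over all the levels in a thin position of genus at most $13km$. For $0 \leq i \leq q$ let
$$I_i = \{ (i-1)n + 1, \ldots, in \}.$$

A {\em zigzag circle} for $I_i$ is a circle with the following height function. It starts at height $\min I_i - 1/4$ and climbs to $\max I_i + 1/4$. On the way, at each $j \in I_i$, it turns back $k$ times from $j + 1/4$ to $j - 1/4$. Then it descends monotonically to its starting point. The climbing side has $2k+1$ points at height $j$. The arc from the first of these to the last is called {\em flight $j$} of the circle.

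Let $\Lambda$ consist of four zigzag circles for each of $I_1, \ldots, I_q$. For $1 \leq j \leq m$ the {\em floor} $F_j$ is a connected oriented surface of genus $\gamma$, with a boundary circle for each of the $8(k+1)$ points of $\Lambda$ at height $j$.

Between heights $j$ and $j+1$, $\Lambda$ consists of monotone arcs, {\em caps} with both ends at height $j$, and {\em cups} with both ends at height $j+1$. For $1 \leq j < m$ there are as many caps as cups, at least $4k$ of each. Form a surface $G_j$ by attaching an annulus to $F_j$ for each cap. Attaching an annulus to $F_{j+1}$ for each cup gives a homeomorphic surface. Identify the two, matching boundary circles as the monotone arcs do, and taking the cores of the cup annuli to the cores of the cap annuli. Then change the identification by a high power of a pseudo-Anosov map that acts trivially on $H_1(G_j; \Z_2)$.

Now $G_j$ has two families of curves, cap curves and cup curves. Each cap curve is homologous mod $2$ to a cup curve, yet the families are more than $K$ apart, for $K = K(L)$ as in Lemma \ref{lemma:cross}. Regard $F_j$ as lying in $G_j \times \{0\}$ and $F_{j+1}$ as lying in $G_j \times \{1\}$.

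In the same way the cups close up $F_1$ to a surface $G_0$, and the caps close up $F_m$ to a surface $G_m$. Let these bound handlebodies $U_0$ and $U_m$ whose disk sets are more than $K$ from the cup curves and cap curves respectively \cite{He}.

\begin{defin} The {\em tower} is the manifold
$$Y = U_0 \cup_{F_1} (G_1 \times I) \cup_{F_2} \cdots \cup_{F_{m-1}} (G_{m-1} \times I) \cup_{F_m} U_m.$$
\end{defin}

Its boundary is $\Lambda \times S^1$. The floors are incompressible, so $Y$ is irreducible. Since they have negative Euler characteristic, they are also $\bdd$-incompressible, and $Y$ is $\bdd$-irreducible.

\bigskip

{\bf Height Property:} $Y$ has a Morse function with $F_j$ at level $j$ that restricts to the height of $\Lambda$ on $\bdd Y$. It decreases into $Y$ at the minima of $\Lambda$ and increases into $Y$ at the maxima. Its only interior critical points are the standard ones in the two handlebodies, each of which has genus $\gamma + 4k + 4$.

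\bigskip

{\bf Homology Property:} The image of $H_1(Y; \Z_2)$ in $H_1(Y, \bdd Y; \Z_2)$ has dimension at least $4k(m-1) - O(1)$.

\bigskip

The first is clear. For the second, a homology in $G_j \times I$ from a cap curve to a cup curve is a relative $2$-cycle of $Y$. There are at least $4k(m-1)$ of these, and they have a dual family of loops in the surfaces $G_j \times \{1/2\}$. The boundary consists of $4q = O(1)$ tori.

A surface in a product with $S^1$ is {\em vertical} if it is a union of fibers.

\begin{lemma} \label{lemma:floors} An $L$-bounded incompressible surface $S \subset Y$ whose boundary consists of fibers is isotopic to a union of parallel copies of floors and of vertical annuli and tori in a collar of $\bdd Y$.
\end{lemma}

\begin{proof} Apply Lemma \ref{lemma:cross} to a product neighborhood of each $G_j$, $0 \leq j \leq m$. The sets $\cD_0, \cD_1$ are cap curves, cup curves or disk sets. For a disk set, extend the product to a thin neighborhood of a spine. We may take $\bdd S$ disjoint from the cap and cup curves and from each $\bdd G_j \times I$. So (1) holds, and there are no arcs of intersection. Condition (2) holds because the only compressions of any $G_j$ are those of $G_0$ into $U_0$ and $G_m$ into $U_m$.

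Hence $S$ can be isotoped to meet a copy of each $G_j$ only near $\bdd G_j$. Off these copies, $Y$ consists of two handlebodies, which contain no component of $S$, and a collar of $\bdd Y$ with the products $F_j \times I$ attached along $\bdd F_j \times I$. Minimize the intersection of $S$ with these annuli. Then $S$ meets the products in copies of floors, and is vertical in the collar.
\end{proof}

In particular, incompressible tori in $Y$ are $\bdd$-parallel, and so are incompressible annuli bounded by fibers.

\section{The fundamental construction} \label{sec:construction}

Let $R$ be a sphere with $3n+2$ round holes centered on the equator. The equator cuts $R$ into a {\em northern disk} and a {\em southern disk}, and cuts each boundary circle into a northern and a southern arc. Going once around the northern disk, name the holes in this order:
$$A, \quad \text{the {\em shared row}}, \quad B, \quad \text{the {\em private row} of } B, \quad \text{the {\em private row} of } A.$$
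Here $A$ and $B$ are single holes and each row has $n$ holes. A {\em junction} is a copy of $R \times S^1$.

For each $i = 1, \ldots, q$ take two junctions. In the first, label the shared row by $I_i$ and each private row by $I_{i-1}$. In the second, label the shared row by $I_{i-1}$ and each private row by $I_i$. In every row the labels decrease in our direction of travel.

Identify the circles $A$ and $B$ of these two junctions with the four zigzag circles for $I_i$. Do this so that all the flights lie in the northern arcs, and occur in {\em increasing} order in our direction of travel, on both $A$ and $B$.

Each label $j \in I_0 \cup \cdots \cup I_q$ has now been used $\ell_j$ times, where $\ell_j = 3$ for $j \in I_0 \cup I_q$ and $\ell_j = 6$ otherwise. So $\sum \ell_j = 6m$. Take a donor $D_j$ with parameters $b, \ell_j, L$. Identify the base circles of $\bdd D_j$ with the holes labeled $j$, so that each southern arc has four marked points, including the two at the ends of a tunnel.

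\begin{defin} $M$ is the closed manifold obtained by gluing the tower and the donors to the junctions by these identifications, fiber to fiber. The directions of the fibers are chosen to make $M$ orientable.
\end{defin}

All the gluing tori are incompressible, and $M$ is irreducible.

Next we define a connected double cover $\tilde M$. Over each donor use $\tilde D_j$. Over the tower use two copies $Y'$ and $Y''$. Over each junction use two copies, attached so that {\em in each copy one of $A \times S^1$, $B \times S^1$ is glued to $Y'$ and the other to $Y''$}. Since all these covers are trivial on the tori, they fit together.

\bigskip

Finally we define a link $\kappa \subset M$. In each donor take the tunnels $\alpha_{D_j}$. For each zigzag circle take an essential arc in a floor, with both ends on the boundary circle of that floor that lies over the descending side. Choose these arcs disjoint. Let $\alpha$ be the union of all the arcs and tunnels. Each gluing torus contains both ends of one arc of $\alpha$, in its southern annulus.

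In each {\em southern solid torus}, $(\text{southern disk}) \times S^1$, join these pairs of ends by an excellent family of arcs. Let $\beta$ be their union and let $\kappa = \alpha \cup \beta$. We can use the same $\beta$ for every $k$.

\begin{lemma} \label{lemma:hyp} $M - \kappa$ is hyperbolic.
\end{lemma}

\begin{proof} Let $X$ be the tower or a donor. No arc of $\alpha$ in $X$ is homotopic into $\bdd X$, and $X - \alpha$ contains no incompressible torus. For donors this is Proposition \ref{prop:donor}. In the tower, such a torus could not be $\bdd$-parallel in $Y$, since the arcs are essential, and could not bound a solid torus. So it would lie in a ball. It would then meet the floors only in trivial circles, which bound disks that miss $\alpha$. So it could be moved off the floors into a product or handlebody, where it compresses.

Let $E$ be the complement in $M$ of the southern solid tori and $\alpha$. It is made of the manifolds $X - \alpha$ and the northern solid tori, glued along the incompressible northern annuli. So $E$ is irreducible. An incompressible torus in $E$ that meets these annuli minimally must contain an annulus in some $X - \alpha$ bounded by fibers. That annulus is $\bdd$-parallel in $X$. The region of parallelism contains no arc of $\alpha$, so it meets $\bdd X$ inside a northern annulus, contradicting minimality. Thus $E$ has no incompressible torus.

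The punctured boundary $T$ of a southern solid torus is incompressible in $E$. For consider a compressing disk that meets the northern annuli minimally. An outermost arc would cut off a disk in a northern solid torus, or in some $X$, whose boundary crosses the northern annuli exactly once. There is no such disk. So the compressing disk lies in some $X$, where it cuts off a ball containing an arc of $\alpha$. This too is impossible. On the other side $T$ is incompressible because $\beta$ is excellent. Hence $M - \kappa$ is irreducible.

Now let an incompressible torus in $M - \kappa$ meet the surfaces $T$ minimally. It must meet them, and since $\beta$ is excellent, its annuli in the southern solid tori are tubes along arcs of $\beta$. So each of its annuli in $E$ is bounded by small circles around $\kappa$. These circles are trivial in $M$ and fibers are not, so the annulus can be moved into some $X - \alpha$. Capped off, it bounds a ball that meets $\alpha$ in one arc. That arc is unknotted in the ball, since $X - \alpha$ has no incompressible torus. So this annulus is also a tube, and the torus is peripheral.

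An atoroidal manifold with more than three boundary tori is not Seifert fibered, so Thurston's hyperbolization theorem applies.
\end{proof}

\section{The genus of the cover}

Let $\tilde \kappa \subset \tilde M$ be the preimage of $\kappa$.

\begin{prop} \label{prop:upper} $g(\tilde M - \tilde \kappa) \leq 12km + 2\gamma + 8k + O(1)$.
\end{prop}

\begin{proof} We define a function $f$ on $\tilde M$. On $Y'$ use the height function, and on $Y''$ use the height function minus $n$. On $\tilde D_j$ use the function of the Cover Property plus $j$. These pieces contribute at most
$$2(\gamma + 4k + 4) + \sum_j 2b\ell_j = 12km + 2\gamma + 8k + O(1)$$
critical points of index $1$.

On each lifted junction $f$ will depend only on the point of $R$. A critical point in $R$ then gives a critical circle, which we perturb to two critical points. A saddle adds one to $c_1 - c_0$, and a maximum or minimum adds nothing. So we must extend the boundary values over $R$ with $O(1)$ saddles.

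Consider a lifted junction for $I_i$. If its circle $A$ is glued to $Y'$, the flights of $A$ are at the levels of the donors labeled by $I_i$. If it is glued to $Y''$, they are at the levels of the donors labeled by $I_{i-1}$. The same goes for $B$. So one of $A, B$ is level with the shared row, and the other with its own private row.

Join each flight by a strip in the northern disk to the hole at its level in that row. Heights increase along $A$ and $B$ and decrease along the rows, so the strips from one circle are nested. The two families are also disjoint from each other, since each of $A, B$ is adjacent both to the shared row and to its own private row.

A flight has $2k$ extrema, and the northern arc of the hole has $2k+2$. So we can choose the end of the strip to match maxima with maxima and minima with minima. In suitable coordinates $(x,y) \in [0, 2k\pi] \times [0,1]$ on the strip, put
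$$f = \text{constant} + \tfrac18 (2-y) \sin x.$$
This has no critical points, and it agrees with the directions of increase given by the Height and Cover Properties.

One row of holes is unused. Along the northern arc of such a hole we remove the oscillations in a collar, using only maxima: moving away from the hole, each valley descends steadily, while each ridge rises to a peak and then descends, until $f$ is constant along the arc.

What remains of $R$ has bounded topology and $O(1)$ extrema on its boundary. So $f$ extends over it with $O(1)$ critical points. On the southern disks we can use the same extension for every $k$. Then $f$ has $O(1)$ minima on $\tilde \kappa$. Drilling out a link adds one $1$-handle for each of its minima, and the bound follows.
\end{proof}

\section{Thin position in $M$} \label{sec:thin}

In this section and the next we assume $g = g(M) \leq 13km$, and fix a thin position of genus $g$. By Proposition \ref{prop:donor} the thin levels can be isotoped off the donors. So each donor $D$ lies in the interior of a block $X = V \cup_H W$.

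Note that $D$, or $D$ minus a collar, cannot lie in $V$ or $W$. For $\pi_1(D)$ injects, is freely indecomposable, and is non-abelian with a $\Z^2$ subgroup, whereas a compression body group is a free product of surface groups and cyclic groups.

\begin{lemma} \label{lemma:local} However $H$ is isotoped in $X$, some meridian of $V$ or $W$ lies in the interior of $D$.
\end{lemma}

\begin{proof} Suppose not, and shrink $D$ slightly so that $\bdd D$ is transverse to $H$. A trivial circle of $H \cap \bdd D$ that is innermost on $\bdd D$ is then trivial in $H$. The usual isotopy removes it without bringing a meridian into $D$. So we may assume all circles are essential in $\bdd D$. Then $H \cap D$ is incompressible in $D$, so it is $\bdd$-parallel, and $D$ minus a collar misses $H$. This is a contradiction.
\end{proof}

\begin{lemma} \label{lemma:both} A block contains at most one donor. If it contains $D_j$, then $H$ can be isotoped so that
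\begin{enumerate}
\item $H - D_j$ is incompressible in $M - D_j$, has essential boundary, and has no $\bdd$-parallel annulus component;
\item $V \cap D_j$ is obtained from a union of solid tori and thickened tori by adding $\nu_j \geq 2k\ell_j - 7$ one-handles. Each of these initial pieces is a collar of an annulus or torus in $\bdd D_j$, or is a solid torus that misses $\bdd D_j$.
\end{enumerate}
\end{lemma}

\begin{proof} Write $D = D_j$. Choose an isotopy of $H$ that starts with a meridian of $V$ outside $D$ and ends with a meridian of $W$ outside $D$. (Compare \cite{Ba}.) By Lemma \ref{lemma:local} and strong irreducibility, the interior of $D$ contains a meridian at every time, one of $V$ at the start and one of $W$ at the end. Both conditions are open, so at some time it contains meridians of both. Then no meridian lies outside the interior of $D$. By Lemma \ref{lemma:local}, there is no second donor in $X$.

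Among positions with both kinds of meridian inside $D$, minimize $|H \cap \bdd D|$. A trivial circle, or a $\bdd$-parallel annulus on either side of $\bdd D$, could be removed without disturbing the two meridians. So there are none. Since the thin levels are incompressible, (1) follows.

All the meridians in $D$ lie in one component of $H \cap D$. By no nesting, any other component would be incompressible, and so a $\bdd$-parallel annulus. So $H \cap D$ is connected, and hence so are $V \cap D$ and $W \cap D$.

Compress $H \cap D$ as far as possible into $V \cap D$, discarding spheres. The result $H'$ is incompressible in $D$. Indeed the boundary of a compressing disk would be an essential curve of $H$ that misses a meridian of $V$. By no nesting it would bound a disk in $V$, hence in $V \cap D$, contrary to maximality. So $H'$ is $\bdd$-parallel. The same holds for compression into $W \cap D$. Since $D$ minus a collar lies in neither $V$ nor $W$, it lies in the connected region between the two compressed surfaces. So the pieces cut off by these surfaces are collars of annuli and tori in $\bdd D$.

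This gives the structure in (2), for both $V \cap D$ and $W \cap D$. If there are no collars then $V \cap D$ is a handlebody, and we start from a solid torus. It follows that $\pi_1(H \cap D) \to \pi_1(W \cap D)$ is onto, and so $\pi_1(V \cap D) \to \pi_1(D)$ is onto. There are at most six thickened tori, so
$$2b\ell_j \leq \rank \pi_1(D) \leq \rank \pi_1(V \cap D) \leq \nu_j + 7. \qedhere$$
\end{proof}

Let $H_j$ be the thick level in the block containing $D_j$. Let $S$ be the union of the thin levels and the surfaces $H_j - D_j$. It is incompressible in the complement of the donors. Isotope it there to meet $\bdd Y$ minimally.

No component of $S$ meets two donors. So no component of its intersection with a junction is horizontal, and we may take them all to be vertical. By Lemma \ref{lemma:floors} and minimality, $S \cap Y$ has no annuli, and any tori in it can be pushed into the junctions. Apply Lemma \ref{lemma:floors} to the rest and add the collar of $\bdd Y$ to the junctions. We have arranged:

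\bigskip

{\bf Standard Position:} $S$ meets the tower in parallel copies of floors, and meets the junctions in vertical annuli and tori.

\bigskip

The arcs of $R$ under these annuli will be called {\em wires}. All wires are disjoint.

We build $M$ by attaching, within the compression body $V$ for $D_j$, the $\nu_j$ one-handles of Lemma \ref{lemma:both} last. This is possible because cutting $V$ along their cocores leaves compression bodies, none of them a ball. Let $M_j \subset M$ be the stage just before these handles are attached. Its boundary consists of thin levels and the compressed $H_j$. So $\bdd M_j$ has no sphere components, lies in $S$ outside $D_j$, and meets no other donor.

\begin{defin} The donor $D_j$, $j \in I_i$, is {\em folded} if $\bdd M_j$ contains in total two or more copies of floors with index in $I_i \cup I_{i+1}$. (Take $I_{q+1}$ to be empty.)
\end{defin}

These are the only floors that meet the junctions adjacent to $D_j$.

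\begin{lemma} \label{lemma:folded} At most $2ng/\gamma$ donors are folded.
\end{lemma}

\begin{proof} For each $I_i$ that has a folded donor, choose one such $D_j$, and choose two consecutive copies of floors in $\bdd M_j$ as in the definition. The part of $Y$ between them lies either in $M_j$ or in its complement. For at least a quarter of these $i$, both the parity of $i$ and the side are the same. Suppose there are $p$ of them. Their regions are pairwise disjoint. Turning the handle structure over if necessary, assume each region lies in its $M_j$.

Use coefficients $\Z_2$. Cap curves and cup curves span the same subspace of $H_1(G_h)$, so $H_1(F_h)$ and $H_1(F_{h+1})$ have the same image there. Hence any cycle in the floor at one end of a region is homologous, across the region, to a cycle in the floor at the other end. Such a homology is a relative $2$-cycle of $M_j$.

Using a symplectic family of $2\gamma$ curves in the first floor, we get $2\gamma$ classes in $H^1(M_j)$ and $2\gamma$ dual loops, all supported in the region. Homotope each loop, within its own $M_j$, into the graph formed by the cores of the $0$-handles and $1$-handles. The classes for one region vanish on the loops for all earlier regions. So the $2\gamma p$ loops are independent in the homology of this graph, which has dimension $g$.

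Thus $p \leq g/2\gamma$, and there are at most $4pn$ folded donors.
\end{proof}

For an unfolded donor $D_j$, let $w_j$ be the number of wires of $\bdd M_j$ that run from a hole labeled $j$ to a zigzag circle. The next lemma is where planarity limits the help that the donors can give.

\begin{lemma} \label{lemma:wires} Summing over unfolded donors,
$$\tfrac12 \sum w_j \leq k\,(3m + 3n + 8q) + O(1).$$
\end{lemma}

\begin{proof} The wires counted by $w_j$ all end on a single copy of a single floor $F_h$. At most four end on descending sides of zigzag circles. The others end on flight $h$ of one of the four circles $A, B$ in two junctions. Say that $D_j$ {\em reaches} these flights.

In one of the two junctions $D_j$ has two holes, in the private rows. In the other it has just one hole, in the shared row. Call $D_j$ {\em exceptional} if it reaches both $A$ and $B$ from its shared hole. A donor that is not exceptional reaches at most three flights.

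An exceptional donor gives an arc from flight $h$ of $A$ to flight $h$ of $B$, made of two wires and an arc across the hole. Different donors give disjoint arcs. Disjoint spanning arcs of an annulus meet its two oriented boundary circles in opposite cyclic orders, but the flights occur in the same cyclic order on $A$ and on $B$. So at most two values of $h$ arise in each junction. The exceptional donors therefore reach at most $8q$ flights from their shared holes. There are $m+n$ donors, so at most $3(m+n) + 8q$ flights are reached in all.

Now fix a flight, with its $2k+1$ points at integer height. Each unfolded donor has at most one wire ending near each point. So the wires we are counting form a simple bipartite planar graph, whose vertices are these points and the $3n$ donor holes of the junction. It remains so if we add a vertex inside the zigzag circle, joined to all $2k+1$ points. A simple bipartite planar graph has fewer than twice as many edges as vertices. So at most $2k + 6n + 3$ of the wires end on the flight, and the lemma follows.
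\end{proof}

\section{Counting handles: the proof of the theorem}

Continue with the handle structure of Section \ref{sec:thin}, and with $\Z_2$ coefficients. Let $\Omega$ be the union of the junctions and the donors. For a stage $U \subset M$ of the handle structure, say a component of $U$ {\em counts} if it meets $Y$ or has $H_1 = 0$. Define
$$\Phi(U) = \dim \operatorname{im}\big(H_1(U) \to H_1(M, \Omega)\big) - \#\{\text{components of $U$ that count}\}.$$
Since $H_1(M, \Omega) = H_1(Y, \bdd Y)$, the Homology Property gives
$$\Phi(M) \geq 4k(m-1) - O(1).$$

\begin{lemma} \label{lemma:phi} A $0$-handle lowers $\Phi$ by one, and a $1$-handle raises it by at most one. A $2$-handle, a $3$-handle or a collar does not raise it.

If $D_j$ is unfolded, its $\nu_j$ one-handles together raise $\Phi$ by at most $w_j/2 + O(1)$.
\end{lemma}

\begin{proof} A $1$-handle that joins two components leaves the image unchanged, and lowers the number that count by at most one. A $1$-handle with both ends on one component raises the dimension of the image by at most one. If it also stops that component from counting, then the component lies in $\Omega$ and the image is unchanged. The other claims in the first paragraph are clear.

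The $\nu_j$ handles lie in $\Omega$. No component of $M_j$ has $H_1 = 0$, since $\bdd M_j$ contains no spheres. A handle with both ends on one component of $U \cap \Omega$ creates a cycle in $\Omega$, and does not change $\Phi$. A component of $U \cap \Omega$ that misses $\bdd Y$ is a whole component of $U$ that does not count, and joining it to another does not change $\Phi$ either. So the total rise is at most the number of components of $M_j \cap \Omega$ that meet both $D_j$ and $\bdd Y$.

In each junction, $M_j$ is the preimage of a union of regions of $R$. Each piece of $M_j \cap D_j$ is attached to at most one such region. So each component we are counting contains a region that meets a hole $c$ labeled $j$, and also meets $A$, $B$ or a hole of another donor.

Since $\bdd M_j$ misses the other donors, each of their holes meets at most one region. So there are $O(1)$ regions of the last kind. Suppose that $p \geq 2$ regions meet both $c$ and $A$. An arc in each of them cuts the annulus between $c$ and $A$ into $p$ sectors. Set aside the sectors, at most two, that contain $B$ or a second hole labeled $j$. In any other sector the two sides lie in different regions of $M_j$. So they are separated by a positive even number of wires of $\bdd M_j$ that run from $c$ to $A$.

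Hence $p$ exceeds half the number of wires from $c$ to $A$ by at most $2$. The same holds for $B$. Now sum over the at most six holes $c$.
\end{proof}

\begin{prop} \label{prop:lower} For fixed $n$,
$$\liminf_{k \to \infty} \frac{g(M)}{km} \geq 13 - \frac{327}{n}.$$
\end{prop}

\begin{proof} We may assume $g \leq 13km$, as we have been doing. Since $c_1 - c_0 = g - 1$, Lemma \ref{lemma:phi} gives
$$g - 1 \geq \Phi(M) + \sum_{D_j \text{ unfolded}} \left(\nu_j - \tfrac12 w_j\right) - O(1).$$
By Lemma \ref{lemma:folded} at most $2ng/\gamma \leq 26m/n$ donors are folded. So by Lemma \ref{lemma:both},
$$\sum_{D_j \text{ unfolded}} \nu_j \geq 12km - 12k \cdot \frac{26m}{n} - O(1).$$
Combine this with the bound on $\Phi(M)$ and with Lemma \ref{lemma:wires}:
$$g \geq 4k(m-1) + 12km - \frac{312\,km}{n} - k(3m + 3n + 8q) - O(1).$$
Since $4 + 3n + 8q \leq 15m/n$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}] By Lemma \ref{lemma:hyp}, $M - \kappa$ is hyperbolic. On each cusp choose a basis $\mu, \lambda$, where $\mu$ bounds a disk in a neighborhood of $\kappa$. Let $N$ be the result of filling each cusp along $(2p+1)\mu + 2\lambda$, with $p$ very large. This slope is long. So is each slope that meets it once, since all of them have $\mu$-coefficient at least $p$ in absolute value. Hence $N$ is hyperbolic and
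$$g(N) = g(M - \kappa) \geq g(M).$$

The filling slopes are trivial in $H_1(M; \Z_2)$. So the cover $\tilde M - \tilde \kappa \to M - \kappa$ extends to a connected, unbranched double cover $\tilde N \to N$. Dehn filling does not raise genus, so $g(\tilde N) \leq g(\tilde M - \tilde \kappa)$.

Recall that $\gamma = km/n$. By Propositions \ref{prop:upper} and \ref{prop:lower}, for fixed large $n$ the genus of $N$ tends to infinity with $k$, and
$$\limsup_{k \to \infty} \frac{g(\tilde N)}{g(N)} \leq \frac{12 + 2/n + 8/n^3}{13 - 327/n}.$$
Choose $n$ so that the right side is less than $12/13 + \epsilon$, and then let $k$ be large.
\end{proof}

\end{document}
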